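\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{assumption}[theorem]{Assumption}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\ve}{\varepsilon}
\DeclareMathOperator{\tr}{tr}

\begin{document}
\title[Singularity models for concave curvature flows]{Classification of singularity models for concave curvature flows}
\author{Claude}
\date{Autonomous unpublished manuscript}

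\begin{abstract}
We classify the singularity models of hypersurfaces contracting by a strictly concave speed of degree one, such as $E_k^{1/k}$, in hyperbolic space or any other Riemannian manifold. No convexity is assumed. Every noncollapsed, uniformly parabolic ancient solution is rotationally symmetric about the axis of its asymptotic cylinder. After a Euclidean factor is removed, it is either compact or a translating entire graph. It is determined by a vector and a nonnegative symmetric matrix, and for inverse concave speeds all small values of these parameters occur. This is a fully nonlinear counterpart of the Bamler--Lai classification for mean curvature flow.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $\Omega_0$ be a compact smooth domain in a Riemannian manifold $N^{n+1}$, $n\ge2$. We move its boundary by
\begin{equation}\label{flow}
\frac{\partial}{\partial t}X=-F(\kappa)\,\nu ,\qquad t\in[0,T),
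\end{equation}
where $\nu$ is the outer normal of $M_t=\partial\Omega_t$ and $\kappa_1\le\dots\le\kappa_n$ are the principal curvatures. A basic example is $F=E_k^{1/k}$, with $E_k$ the normalized $k$th elementary symmetric function.

For sufficiently convex initial data, the only singularity of this example is a round point. This is due to Huisken \cite{Hui84} and Andrews \cite{And07} in Euclidean space and to Gerhardt \cite{Ger15} in the sphere. In hyperbolic space, Andrews and Chen \cite{AC17} proved it for $k=1$ under positive Ricci curvature, and Luo, Wei and Zhou \cite{LWZ} for every $k$ under positive sectional curvature. Under weaker conditions, such as positive scalar curvature, one has to allow for necks. The problem is then to list all the possible singularity models.

For mean convex mean curvature flow this problem is solved. The models are convex and noncollapsed \cite{HS99,Wh03,HK17}. They were classified by Brendle and Choi \cite{BC} and Angenent, Daskalopoulos and \v Se\v sum \cite{ADS} in the two-convex case, in a series of works including \cite{CHH,CH} in $\R^4$, and by Bamler and Lai \cite{BL} in general. Besides cylinders and ovals, the list contains the translators of \cite{HIMW}.

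Much less is known for nonlinear speeds, where no analogue of Huisken's monotonicity formula is available. Brendle and Huisken \cite{BH17} proved convexity and gradient estimates for a two-convex flow, and Lynch \cite{Ly22} proved a convexity estimate for certain concave speeds close to the mean curvature. Convex ancient solutions are studied in \cite{LZ,Ly22b,SZ}. The result closest to ours is that of Cogo, Lynch and Vi\v c\'anek Mart\'inez \cite{CLV}. Under strict inverse concavity, they show that a noncompact, noncollapsed, convex and \emph{uniformly two-convex} ancient solution is a cylinder or a bowl soliton. Here we treat all cylinders $\mathbb S^m\times\R^{n-m}$, without assuming convexity, for the following speeds.

\begin{assumption}\label{ass}
$\Gamma\subset\R^n$ is an open, convex, symmetric cone which contains the positive cone $\Gamma_+$ but not $(0,\dots,0,1)$. The function $F\in C^\infty(\Gamma)\cap C(\overline\Gamma)$ is symmetric, and:
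\begin{enumerate}
\item[(i)] $F$ is homogeneous of degree one, $F>0$ and $\dot F^i>0$ in $\Gamma$, and $F=0$ on $\partial\Gamma$;
\item[(ii)] $\ddot F^{ij}(\kappa)\xi_i\xi_j<0$ unless $\xi$ is a multiple of $\kappa$.
\end{enumerate}
\end{assumption}

We call $F$ \emph{inverse concave} if $F(\kappa_1^{-1},\dots,\kappa_n^{-1})^{-1}$ is concave on $\Gamma_+$. Concave speeds without this property may fail to preserve convexity \cite{AMZ}.

\begin{remark}\label{examples}
The following speeds satisfy Assumption \ref{ass} and are inverse concave: $(E_k/E_j)^{1/(k-j)}$ on the G\aa rding cone $\Gamma_k$, for $0\le j<k\le n$ and $k\geq 2$; and $\big(\sum_{i_1<\dots<i_k}(\kappa_{i_1}+\dots+\kappa_{i_k})^{-1}\big)^{-1}$ on $\{\kappa_1+\dots+\kappa_k>0\}$, for $k<n$.
\end{remark}

The flow is uniformly parabolic when
\begin{equation}\label{pinch}
|A|\le C_0F .
\end{equation}
A \emph{model} is a smooth solution $M_t=\partial\Omega_t\subset\R^{n+1}$, $-\infty<t<t_1\le\infty$, properly embedded in $\R^{n+1}\times(-\infty,t_1)$, which satisfies \eqref{pinch} and has an inscribed ball of radius $\alpha/F$ at each point, for some $\alpha>0$. Its \emph{arrival function} $u$ equals $-t$ on $M_t$ and $-t_1$ on $\bigcap_t\Omega_t$. We shall see that $u$ is defined on all of $\R^{n+1}$. Write
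\[
x=(y,z)\in\R^{m+1}\times\R^\ell,\quad \ell=n-m,\quad F_m=F(\underbrace{1,\dots,1}_{m},0,\dots,0),\quad U=\frac{|y|^2}{2F_m},
\]
where the argument of $F$ is required to lie in $\Gamma$. Thus $U$ is the arrival function of a shrinking cylinder.

\begin{theorem}\label{thm-structure}
Let $F$ satisfy Assumption \ref{ass} and let $M_t$ be a model. For some $m$ and after a rigid motion, $u$ depends only on $|y|$ and $z$, and $u=U+o(|x|^2)$ at infinity. Moreover $M_t=M_t'\times\R^d$ for some $d\geq0$, where either
\begin{enumerate}
\item[(i)] $M'_t$ is closed, star-shaped and symmetric in every coordinate hyperplane; or
\item[(ii)] $M'_t$ is a translator $\{z_1=\phi(x')+\lambda t\}$. Here $\lambda>0$, and $\phi$ is an entire function of the remaining variables which is even in each of them and tends to $+\infty$ at infinity.
\end{enumerate}
\end{theorem}

To tell the models apart, fix a smooth function $\chi=\chi_1(|y|)\chi_2(|z|)\ge0$ of integral one, supported in $B_1\setminus\{y=0\}$, with $\chi_2$ nonincreasing. Put
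\begin{equation}\label{jet}
\beta(u)=\int\chi\,D_zu\in\R^\ell,\qquad Q(u)=\int\chi\,D_z^2u\in\mathrm{Sym}(\ell).
\end{equation}
For fixed $m<n$, $C_0$ and $\alpha$, let $\cM_\delta$ be the set of $O(m+1)$-invariant models with $|u-U|\le\delta(1+|x|^2)$. By Theorem \ref{thm-structure}, a rigid motion and a dilation bring any model with these $m,C_0,\alpha$ into $\cM_\delta$, with $(\beta,Q)$ as small as we wish.

\begin{theorem}\label{thm-class}
Let $F$ satisfy Assumption \ref{ass}. For small $\delta>0$ the following hold.
\begin{enumerate}
\item[(i)] Two members of $\cM_\delta$ with the same $(\beta,Q)$ agree, after a time shift, as long as both are defined.
\item[(ii)] Every member has $Q\ge0$, and $D_eu$ is constant exactly when $e\in\ker Q$. In particular, it is a translator if and only if $\beta\not\perp\ker Q$.
\item[(iii)] Suppose $F$ is inverse concave, $C_0\ge m/F_m$ and $\alpha\le F_m$. Then every sufficiently small pair $(\beta,Q)$ with $Q\ge0$ comes from a convex member of $\cM_\delta$.
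\end{enumerate}
\end{theorem}

For inverse concave speeds this is a complete list, and it shows that every model is convex. Up to similarity, the translators asymptotic to $\mathbb S^m\times\R^\ell$ depend on $\ell-1$ parameters. For general concave speeds we do not prove existence or convexity. The list contains all blow-up limits of closed flows:

\begin{theorem}\label{thm-blowup}
Let $F$ satisfy Assumption \ref{ass}, and let $M_t\subset N$ be a closed embedded solution of \eqref{flow} satisfying \eqref{pinch}, with $T<\infty$. If $p_i\in M_{t_i}$ and $F(p_i)\to\infty$, then the flows dilated by $F(p_i)$ about $(p_i,t_i)$ subconverge to a model, smoothly on compact subsets of $\R^{n+1}\times(-\infty,0]$.
\end{theorem}

Condition \eqref{pinch} is automatic in $\R^{n+1}$ and $\mathbb S^{n+1}$, and in every $N$ if $\dot F$ is bounded (Proposition \ref{prop-pinch}). In the setting of \cite{LWZ} we obtain the following.

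\begin{corollary}\label{cor}
Let $M_0\subset\mathbb H^{n+1}$ be closed, connected and embedded. Suppose either that $M_0$ has positive scalar curvature and $F=E_2^{1/2}$, or that $\kappa\in\Gamma_k$ on $M_0$ and $F=E_k/E_{k-1}$ with $2\le k\le n$. Then the curvature blows up in finite time. Every blow-up limit as in Theorem \ref{thm-blowup} is, up to similarity, a shrinking sphere or one of the convex solutions in Theorem \ref{thm-class}(iii).
\end{corollary}

\begin{remark}
If $\ell=1$, the data of a centered model are $(0,Q)$ or $(\beta,0)$, and a dilation adjusts the remaining number. So up to similarity there is at most one compact model and at most one translator with $m=n-1$. For our speeds, this gives the uniqueness of the two-convex oval conjectured in \cite{CLV}.
\end{remark}

The proof is built on the linearized equation for $u$. Strict concavity makes $H/F$ a strict subsolution, and this replaces the monotonicity formula. The key step is Proposition \ref{prop-key}: at large scales, a solution of the linearized equation with quadratic growth, or the difference of two arrival functions, is close to a quadratic polynomial. The estimate holds up to the axis of the cylinder, so the tip regions never have to be analyzed. Applied to rotations it gives the symmetry, applied to differences it gives uniqueness, and applied to translations it gives the alternative in Theorem \ref{thm-structure}.

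Several tools come from earlier work. The noncollapsing argument follows \cite{ALM,BH17}, and the form of the curvature estimate follows \cite{HK17}. The growth argument is of the kind used in \cite{CM,Si}, and Lemma \ref{lem-compare} is in the spirit of Ilmanen's avoidance principle \cite{Il}. The Riccati law for $Q$ is familiar from mean curvature flow \cite{DH24}. The construction of ovals from ellipsoids goes back to \cite{Wh03,DH21}. Parameters like $(\beta,Q)$, and translators as limits of ovals, appear in \cite{BL}.

Section \ref{sec2} contains preliminaries, and Section \ref{sec3} the curvature estimates. The key proposition is proved in Section \ref{sec4}, and symmetry and uniqueness in Section \ref{sec5}. Sections \ref{sec6} and \ref{sec7} complete the proofs of the theorems.

\section{Preliminaries}\label{sec2}

\subsection{Symmetric functions}
We have $H>0$ on $\overline\Gamma\setminus\{0\}$, since otherwise symmetry and convexity would put the half-space $\{H>0\}$ inside $\Gamma$. Hence \eqref{pinch} is equivalent to an upper bound for $H/F$. It confines $\kappa/F$ to a compact subset of $\Gamma$. We also regard $F$ as a function of symmetric matrices.

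\begin{lemma}\label{lem-strict}
Under \eqref{pinch}, every totally symmetric three-tensor $S$ satisfies
\[
\sum_i\ddot F^{jk,pq}S_{ijk}S_{ipq}\le-c|S|^2/F .
\]
\end{lemma}
\begin{proof}
The quotients $(\dot F^i-\dot F^j)/(\kappa_i-\kappa_j)$ are negative, because $e_i-e_j$ is never radial in $\Gamma$. By \cite[Theorem 5.1]{And07}, the matrix Hessian of $F$ at $A$ is therefore nonpositive with kernel $\R A$. If the sum vanishes, then $S_{ijk}=a_iA_{jk}$. If $a\ne0$, the symmetry of $S$ forces $A$ to have rank one, which is excluded. Compactness gives $c$.
\end{proof}

In Remark \ref{examples} only the strictness in (ii) for the first family needs comment. By G\aa rding's theory \cite{Ga}, $E_k(\kappa+s\xi)=E_k(\kappa)\prod_i(1+sa_i)$ with real $a_i$. Differentiation in the direction $(1,\dots,1)$ gives $(E_{k-1}/E_k)(\kappa+s\xi)=\sum_ic_i/(1+sa_i)$ with $c_i>0$. So $E_k/E_{k-1}$ has negative second derivative unless all $a_i$ coincide. In that case $\xi$ is radial, since $\Gamma_k$ contains no line. The other quotients are geometric means of consecutive ones.

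\subsection{Evolution equations}
Let $L=\dot F^{ij}\nabla_i\nabla_j$, and let $|\cdot|_F$ denote contraction with $\dot F^{ij}$. Set
\[
r=\frac1F,\quad v=\frac HF,\quad Y=\frac\nu F,\quad \cE=\frac{|\nabla A|^2}{F^2},\quad
\cL=\partial_t-L-2\dot F^{ij}\nabla_i\log F\,\nabla_j .
\]
In $\R^{n+1}$ we have $(\partial_t-L)X=0$. The operator $\partial_t-L-|A|_F^2$ annihilates $F$ and the normal component of each Killing field, and sends $H$ to $\sum_i\ddot F(\nabla_iA,\nabla_iA)$; see \cite{And07,ALM}. Under \eqref{pinch} it follows that
\begin{gather}
\cL v\le-c\,\cE,\qquad \cL Y=0,\qquad \cL X=-2\dot F^{ij}\nabla_i\log F\,\nabla_jX,\label{ev1}\\
\cL r=-|A|_F^2\,r\le-c/r,\qquad \cL\log F\ge-C\cE,\label{ev2}
\end{gather}
and that $\cL\langle\xi,Y\rangle=0$ for every Killing field $\xi$.

For flows in $N$, we embed a compact neighborhood of $\Omega_0$ isometrically in some Euclidean space and view $X,\nu,Y$ as vectors there. With constants depending on a bound for $\dot F$,
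\begin{equation}\label{evN}
\begin{aligned}
(\partial_t-L)X&=O^\perp(1),& (\partial_t-L-|A|_F^2)\nu&=O(1)+O^\perp(|A|),\\
(\partial_t-L-|A|_F^2)F&=O(F),& (\partial_t-L-|A|_F^2)H&=\textstyle\sum_i\ddot F(\nabla_iA,\nabla_iA)+O(|A|+1),
\end{aligned}
\end{equation}
where $O^\perp$ denotes a vector normal to $N$. Also $\nabla A$ is totally symmetric up to $O(1)$. So after dilation by $\rho^{-1}$, \eqref{ev1} holds with errors $O(\rho)$ wherever the dilated $r$ is bounded.

\subsection{Uniform parabolicity}

\begin{proposition}\label{prop-pinch}
A closed solution with $T<\infty$ satisfies \eqref{pinch} in each of the following cases.
\begin{enumerate}
\item[(a)] $\dot F$ is bounded on $\Gamma$.
\item[(b)] $N=\R^{n+1}$ or $\mathbb S^{n+1}$.
\item[(c)] $N=\mathbb H^{n+1}$, $F=E_2^{1/2}$, and $M_0$ has positive scalar curvature.
\end{enumerate}
\end{proposition}
\begin{proof}
In case (a), \eqref{evN} gives $F\ge ce^{-Ct}$ and then $\cL v\le C(v+1)$. In a space form of curvature $K$, with $\tau=\sum_i\dot F^i$, we have
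\[
(\partial_t-L)F=(|A|_F^2+K\tau)F,\qquad(\partial_t-L)H\le(|A|_F^2-K\tau)H+2nKF .
\]
Concavity gives $\tau v\ge n$, so $\cL v\le0$ if $K\ge0$. This is (b). In case (c), $F>1$ initially. Here $\tau=E_1/F$, and Newton's inequalities give $|A|_F^2\ge E_1F=\tau F^2$. The reaction coefficient in the equation for $H/(F-1)$ is thus at most
\[
\frac{\tau(2F-1)-|A|_F^2}{F-1}\le-\tau(F-1).
\]
So $nF\le H\le C(F-1)$ persists.
\end{proof}

\section{Curvature estimates}\label{sec3}

In this section a \emph{closed flow} is a solution as in Theorem \ref{thm-blowup}. By \eqref{evN}, $r$ is bounded above along it. Embeddedness is automatically preserved, since the domains shrink and two mean convex sheets cannot touch from the inside.

\subsection{Noncollapsing}
In $\R^{n+1}$, a lower bound $\alpha r$ for the inscribed radius of a closed hypersurface is preserved \cite{ALM}. We need a Riemannian version.

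\begin{lemma}\label{lem-nc}
For a closed flow there is $\alpha>0$ such that, for each $p\in M_t$, the Euclidean ball of radius $\alpha r(p)$ centered at $p-\alpha Y(p)$ meets $N$ inside $\Omega_t$.
\end{lemma}
\begin{proof}
Let $\Phi=\Lambda e^{Kt}F$ with $K,\Lambda$ large, so that $\Phi\ge2|A|$. For $p,q\in M_t$ put $\omega=q-p$, $d=|\omega|$ and
\[
Z=\tfrac12\Phi(p)d^2+\langle\omega,\nu(p)\rangle .
\]
It suffices to show that $Z>0$ for $p\ne q$. This holds initially and near the diagonal. Consider a first zero. There $\Phi d\le2$, and $\mathbf n=\nu(p)+\Phi\omega$ is a unit vector orthogonal to $T_qM_t$. Its component normal to $N$ is $O(d)$, because that of $\omega$ is $O(d^2)$. Also $\langle\mathbf n,\nu(q)\rangle>0$, because the touching ball meets $N$ inside $\Omega_t$.

Let $e_i$ be principal directions at $p$, and $\theta_i=\langle e_i,\omega\rangle/d$. Reflection in $\omega^\perp$ takes $\nu(p)$ to $\mathbf n$. Hence $T_qM_t$ has an orthonormal basis
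\[
\tilde e_i=e_i-2\theta_i\omega/d+O^\perp(d)+O(d^2).
\]
Criticality in $p$ gives $\nabla_i\Phi=2(\Phi-\kappa_i)\theta_i/d+O(1)$. Let $D_i$ denote differentiation along the pair of geodesics with velocities $(e_i,\tilde e_i)$. The terms of $D_i^2Z$ that are quadratic in first derivatives are
\[
2\nabla_i\Phi\langle\omega,\tilde e_i-e_i\rangle+\Phi|\tilde e_i-e_i|^2+2\langle\tilde e_i-e_i,D_i\nu\rangle=-4(\Phi-\kappa_i)\theta_i^2+O(d).
\]
Concavity and homogeneity give $F(q)\le\sum_i\dot F^i(p)A_q(\tilde e_i,\tilde e_i)$. We now use \eqref{evN}. The terms containing $|A|_F^2$ cancel since $Z=0$, and we find
\[
0\ge\Big(\partial_t-\sum_i\dot F^iD_i^2\Big)Z\ge\tfrac12(K-C)\Phi d^2+c\,\Phi\sum_i\theta_i^2-Cd .
\]
If $\Phi d\ge1$, this is impossible for large $K$. If $\Phi d\le1$, then $\sum\theta_i^2=1-\frac14\Phi^2d^2+O(d^2)\ge\frac12$, and it is impossible for large $\Lambda$.
\end{proof}

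\subsection{A local bound for the speed}

\begin{proposition}\label{prop-curv}
On a model, and on a closed flow at times $\ge T/2$,
\begin{gather}
r(p)\le C\big(r(q)+|p-q|\big)\qquad(p\in M_t,\ q\in M_s,\ s\le t),\label{harn}\\
|\nabla^jA|\le C_jF^{j+1}.\label{deriv}
\end{gather}
For a model the constants depend only on $F,C_0,\alpha$. For a closed flow in $\R^{n+1}$ they depend in addition only on positive lower bounds for the speed and for $T$.
\end{proposition}
\begin{proof}
For a closed flow we prove \eqref{harn} for $s\ge T/4$. We choose constants $\eta,\Lambda,\delta,\ve$ in this order. Suppose \eqref{harn} fails along a sequence, and dilate by $\rho^{-1}$, where $\rho=r(q)+|p-q|/\ve$. For closed flows $\rho\to0$. We may then assume $q=0$, $s=0$, $r(q)\le1$, $|p|\le\ve$ and $r(p)\to\infty$. Put
\[
e=\nu(p),\qquad h=\langle X-p,e\rangle,\qquad Y'=Y-\langle Y,e\rangle e,\qquad \xi=1+|X|^2+r^2-t .
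\]
Earlier slices avoid the inscribed ball at $p$. Hence eventually $h\ge-\ve$ on the compact set $\{\xi\le\Lambda^2,\ t\le0\}$. On this set consider
\[
\Psi=\eta\log(2+h/\ve)+\eta\log\xi-v-\frac1{2\Lambda}\sqrt{\delta^2+|Y'|^2}.
\]
Up to errors tending to zero along the sequence, \eqref{ev1} and $r^2=|Y|^2$ give
\[
\cL\log(2\ve+h)\ge\frac{c|\nabla h|^2}{(2\ve+h)^2}-C\cE,\qquad \cL\log\xi\ge-C-C\cE .
\]
Fix $\eta$ so that $-\cL v$ absorbs the terms in $\cE$. Then fix $\Lambda$ so large that $\Psi>\eta\log6\ge\Psi(q)$ where $\xi=\Lambda^2$. At a minimum of $\Psi$ we then have $\cL\Psi\le0$ and $2\ve+h\le C\ve$.

The tangential part of $\nabla Y$ is $A/F$, which has at least two eigenvalues of modulus $\ge c$. In their span there is a unit vector along which $\langle Y,e\rangle$ has zero derivative. So $|\nabla Y'|\ge c$. Since $\cL Y'=o(1)$, we obtain at the minimum
\[
0\ge\frac{c}{\ve^2}|\nabla h|^2+\frac{c}{\Lambda\delta}\mathbf 1_{\{|Y'|\le\delta\}}-C .
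\]
For small $\delta$ this forces $|Y'|>\delta$. But then $|\nabla h|=|Y'|/r+o(1)\ge\delta/(2\Lambda)$, which is a contradiction for small $\ve$.

For \eqref{deriv}, dilate so that $F(p)=1$. By \eqref{harn}, the flow is a graph of bounded curvature on a backward parabolic neighborhood of $p$ of definite size. The graph solves a concave, uniformly parabolic equation. The Evans--Krylov estimate \cite[Ch.~XIV]{Li} bounds it in $C^{2,\theta}$. Thus $F\ge\frac12$ on a smaller neighborhood, and the Schauder estimates apply.
\end{proof}

\subsection{The class of limits}\label{sec-class}
Limits of rescaled flows could at first have singular points. We therefore fix constants and let $\cA$ be the class of continuous functions $u:\R^{n+1}\to\R$, each given with a number $a\in[-\infty,\inf u]$, such that $\cD=\{u>a\}$ is nonempty and:
\begin{enumerate}
\item[(A1)] $u\in C^{1,1}_{\rm loc}(\cD)$ and $|D^2u|\le C$. The function $r=|Du|$ satisfies $r(x)\le C(r(x')+|x-x'|)$ for $x,x'\in\cD$.
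\item[(A2)] $\sup_{B_s(x)}u\ge u(x)+cs^2$ for $x\in\cD$ and $s>0$.
\item[(A3)] On $\cR=\{x\in\cD:r>0\}$, $u$ is smooth and $|D^ju|\le C_jr^{2-j}$ for $j\geq2$. There the level sets $\{u=-t\}$ satisfy \eqref{flow} and \eqref{pinch}, so that $Du=Y$.
\end{enumerate}

Arrival functions of models belong to $\cA$. Indeed, \eqref{deriv} gives the derivative bounds. These prevent $u$ from becoming infinite along a bounded segment, so $u$ is defined everywhere. If $u(x)\le u(x')$, the inequality in (A1) is \eqref{harn}. Otherwise, follow the segment from $x$ towards $x'$ until it meets the level set of $x'$, and use $|D^2u|\le C$ and then \eqref{harn}. Property (A2) is comparison with shrinking spheres. The same arguments apply to closed flows at small scales, so limits of their rescaled arrival functions also lie in $\cA$.

The class $\cA$ is invariant under rigid motions, addition of constants, truncations $\max(u,a')$, and the dilations
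\[
u_R(x)=R^{-2}u(Rx).
\]
By (A2), $\cR$ is dense in $\cD$. By (A1),
\begin{equation}\label{lip}
|u(x)-u(p)|\le C\big(r(p)+|x-p|\big)|x-p|\qquad(p\in\cD).
\end{equation}
Suppose $p_i\in\cD_i$, and $p_i$, $u_i(p_i)$, $r_i(p_i)$ are bounded. Then $u_i$ subconverges locally uniformly to some $u\in\cA$, and smoothly on $\cR$. We use this topology on $\cA$.

The following consequence of (A3) deals with the final time. If $u_i\to u$, $\cR_i\ni x_i\to x$ and $r_i(x_i)\to r_0>0$, then backward parabolic neighborhoods of $x_i$ of size $cr_0$ subconverge smoothly. We call the limit a \emph{sheet at $x$}. Its speed at $x$ is $1/r_0$, its slices lie in level sets of $u$, and its part strictly before the time of $x$ is an open subset of $\cR$.

\section{Behavior at large scales}\label{sec4}

\subsection{Cylindrical limits}

\begin{lemma}\label{lem-max}
There is $K_1\geq1$ with the following property. Let $u\in\cA$, $q\in\cR$ and $r(q)\le\rho\le R$. Put
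\[
W=\{x\in\overline B_R(q):u\ge u(q),\ 0<r\le\rho\},\qquad W_\rho=W\cap\{r=\rho\}.
\]
\begin{enumerate}
\item[(a)] Let $\psi$ be continuous on $\cR$, and smooth with $\cL\psi\le0$ where $\psi>0$. If $\psi\le1$ on $W$ and $\psi\le0$ on $W_\rho$, then $\psi(q)\le K_1\rho/R$.
\item[(b)] If $R=2K_1\rho$, and $\psi\ge0$ and $\cL\psi\ge0$ on $W$, then $\psi\le2\psi(q)$ at some point of $W_\rho$.
\end{enumerate}
\end{lemma}
\begin{proof}
Consider the nonnegative functions
\[
\psi_1=\frac{|x-q|^2}{R^2}+K_1\frac{\rho-r}{R},\qquad\psi_2=\eta\log\frac\rho r+\sup v-v
\]
on $W$. Since $\cE\le Cr^{-2}$, \eqref{ev1} and \eqref{ev2} give $\cL\psi_1>0$ and $\cL\psi_2\ge0$ for large $K_1$ and small $\eta$. The function $\psi-\psi_1-\ve\psi_2$ tends to $-\infty$ as $r\to0$, and is nonpositive where $r=\rho$ or $|x-q|=R$. By the maximum principle it is nonpositive on $W$. Letting $\ve\to0$ gives (a). For (b), applying (a) to the constant $1$ shows that the compact set $W_\rho$ is nonempty. If $\mu=\min_{W_\rho}\psi>0$, apply (a) to $1-\psi/\mu$.
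\end{proof}

A \emph{cylinder function} is a rotation of $U$, for some $m$.

\begin{lemma}\label{lem-cyl}
Let $u_i\to u$ in $\cA$, with $u(0)=0$ and $v_i\le\Theta$. Suppose there are $q_i\in\cR_i$ with $q_i\to0$, $r_i(q_i)\to0$ and $v_i(q_i)\to\Theta$. Then $u$ is a cylinder function. In particular, for any $u\in\cA$, every limit of $u_R$ as $R\to\infty$ is a cylinder function.
\end{lemma}
\begin{proof}
Fix $\rho>0$. Lemma \ref{lem-max}(b), applied to $\Theta-v_i$, gives a sheet on which $v$ attains $\Theta$ at its base point. By the strong maximum principle there is $x\in\cR$ with $v(x)=\Theta$ and $|x|+r(x)\le C\rho$. By the same principle and \eqref{ev1}, $\nabla A=0$ at every point reached from $x$ by a path in $\cR$ along which $u$ does not decrease.

Thus $r$ is constant on the component of $\cR\cap\{u=u(x)\}$ through $x$. This component is therefore complete, and having parallel second fundamental form, it is a round cylinder. Going backward in time, it expands through coaxial cylinders. So outside a tube of radius at most $C\rho$, whose axis passes within $C\rho$ of the origin, $u$ is a translated cylinder function plus a constant. The polynomials obtained for different $\rho$ agree on an open set, so they coincide. Let $\rho\to0$. For the last assertion take $\Theta=\sup v$.
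\end{proof}

If $u_i\to U$, the convergence is smooth off the axis $\{y=0\}$. By (A1), we also have $r_i\le C|y|+o(1)$ on bounded sets.

\subsection{A localized comparison principle}
The next lemma is the nonlinear version of Lemma \ref{lem-max}(a). Passing to a parallel hypersurface plays the role of the term $-r$ in $\psi_1$.

\begin{lemma}\label{lem-compare}
There is $K$ such that the following cannot happen: $u,\tilde u\in\cA$, $\ve>0$, $x\in\cD(u)$, $r(x)\le1$, $\varphi$ is smooth with $|D\varphi|,\|D^2\varphi\|\le\ve$ on $B_{3K\ve}(x)$, and $(x,x')$ maximizes
\[
u(\xi)-\varphi(\xi)-\tilde u(\xi')\quad\text{over}\quad \xi\in B_{3K\ve}(x),\ |\xi-\xi'|\le K\ve .
\]
\end{lemma}
\begin{proof}
Suppose it happens, and put $d=K\ve$ and $f=u-\varphi$. The constants below do not depend on $K$. We claim that $r:=r(x)\ge cd$ for large $K$. Indeed, $u\le u(x)+\ve|\cdot-x|$ on $B_d(x')$. If the claim failed along a sequence with $K\to\infty$, we could rescale $u-u(x)$ about $x$ at a scale $s$ with $\max(r,\ve)\ll s\ll d$. The limit would be a member of $\cA$ which is nonpositive on a half-space. This contradicts Lemma \ref{lem-cyl}.

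Hence $|Df(x)|$ is comparable to $r$. Let $\mathbf n$ and $A_f$ be the normal and second fundamental form at $x$ of $\Sigma=\{f=f(x)\}$. Then $x'=x-d\mathbf n$ and $d|A_f|\le C$. Up to a rotation, $|Df|A_f$ differs from the matrix $A/F$ of $u$ by $O(\ve/r)$, and $\ve/r\le C/K$.

Maximality gives $\tilde u(x'+s\mathbf n)-\tilde u(x')\ge f(x+s\mathbf n)-f(x)$. By the mean value theorem, $D_{\mathbf n}\tilde u\ge|Df(x)|-o(1)$ at points tending to $x'$. So $\tilde u$ has a sheet at $x'$, whose final slice $\tilde\Sigma$ satisfies
\begin{equation}\label{sheet}
|Df(x)|\,F(\tilde A)\le1\quad\text{at }x'.
\end{equation}
By maximality again, $\tilde\Sigma$ is locally at distance at least $d$ from $\Sigma$. So its normal at $x'$ is $\mathbf n$, and the second variation of distance gives
\[
\tilde A(\zeta',\zeta')\ge A_f(\zeta,\zeta)-|\zeta-\zeta'|^2/d\qquad(\zeta,\zeta'\perp\mathbf n).
\]
Taking $\zeta=\zeta'+\theta dA_f\zeta'$ with a small fixed $\theta>0$, we get $\tilde A\ge A_f+\theta dA_f^2$. Therefore
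\[
|Df(x)|\,F(\tilde A)\ge1-C\ve/r+cK\ve/r,
\]
which contradicts \eqref{sheet} for large $K$.
\end{proof}

\subsection{Approximation by polynomials}
Let $b>0$ be the value of $\dot F^i$ in the flat directions of the cylinder $U$. Let $\cP_1$ be the space of affine functions. Let $\cP_2$ be spanned by $\cP_1$, the products $y_jz_k$, and the functions
\[
\tfrac12\langle Qz,z\rangle-b(\tr Q)U,\qquad Q\in\mathrm{Sym}(\ell).
\]

\begin{lemma}\label{lem-liouville}
Let $d\in\{1,2\}$ and $\gamma=d+1/n$. Suppose $\cL\psi=0$ on $\{y\ne0\}$ for the flow $U$, and $|\psi|\le C(1+|x|)^\gamma$. Then $\psi\in\cP_d$.
\end{lemma}
\begin{proof}
With $t=-U$ we have $\cL=\partial_t-b\Delta_z-(2m|t|)^{-1}\Delta_{\mathbb S^m}$. The coefficient in $\psi$ of a spherical harmonic of degree $k$ is $|t|^{\gamma_k/2}h(z,t)$, where $\gamma_k=k(k+m-1)/m$ and $h_t=b\Delta h$. Representing $h$ by the heat kernel from time $-s$ gives $D_z^jh(z,t)=O(s^{(\gamma-\gamma_k-j)/2})$ as $s\to\infty$. So $D_z^jh=0$ when $j+\gamma_k>\gamma$. Finally $\gamma_0=0$, $\gamma_1=1$, and $\gamma_k\ge2+2/n$ for $k\ge2$.
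\end{proof}

\begin{proposition}\label{prop-key}
Let $d,\gamma$ be as above. Let $u_i\to U$ in $\cA$, and suppose that $(u_i)_{S_i}$ subconverges to a cylinder function for every sequence $S_i\ge1$. Let $w_i\not\equiv0$ satisfy $|w_i|\le C_i(1+|x|)^d$, and assume one of the following.
\begin{enumerate}
\item[(L)] $w_i$ is defined on $\cR_i$ and $\cL w_i=0$.
\item[(N)] $w_i=u_i-\tilde u_i$, where $\tilde u_i\in\cA$ has the same value of $a$ as $u_i$, and $|u_i-U|+|\tilde u_i-U|\le o(1)(1+|x|^2)$.
\end{enumerate}
Put $\omega_i=\sup_{B_1}|w_i|$. Then, along a subsequence, $|w_i|\le C\omega_i(1+|x|)^\gamma$, and $w_i/\omega_i$ converges smoothly off the axis to a nonzero $P\in\cP_d$. In case {\rm(L)} the convergence is uniform on bounded subsets of $\cR_i$.
\end{proposition}
\begin{proof}
Fix $\Lambda>1$ such that $\sup_{B_{1/\Lambda}}|P|\ge2\Lambda^{-\gamma}\sup_{B_1}|P|$ for all polynomials of degree at most $d$. Choose $S_i\in\{1,\Lambda,\Lambda^2,\dots\}$ maximizing $S^{-\gamma}\sup_{B_S}|w_i|$. Dilate so that $S_i$ becomes $1$, and rotate so that the limiting cylinder function is again written $U$. Let $\ve_i$ be the new value of $\sup_{B_1}|w_i|$, and $\psi_i=w_i/\ve_i$. Then $|\psi_i|\le C(1+|x|)^\gamma$. In case (N), $\ve_i\to0$.

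Off the axis, $\psi_i$ subconverges smoothly to a solution $P$ of $\cL P=0$. In case (L) this follows from the Schauder estimates. In case (N), write both flows as graphs over the cylinder. The difference of the graph functions solves a linear parabolic equation which converges smoothly to the linearized flow. Moreover $-w_i$ is this difference times a factor converging smoothly to $1/F$. By Lemma \ref{lem-liouville}, $P\in\cP_d$.

Now let $x_i\to x$ with $x$ on the axis. In case (L), apply Lemma \ref{lem-max}(a) at $x_i$ to suitable affine functions of $\psi_i$. Points with $r_i=\rho$ stay away from the axis, so for $\rho\le R\le1$,
\[
\limsup_i|\psi_i(x_i)-P(x)|\le CR+C\rho/R .
\]
Hence $\psi_i(x_i)\to P(x)$.

In case (N) we claim that $\limsup|\psi_i(x_i)|\le|P(x)|$. If not, exchanging $u_i$ and $\tilde u_i$ if necessary, we may assume $\psi_i(x_i)\ge\theta+3\sigma$, where $\theta=|P(x)|$ and $\sigma>0$. Choose $\mu$ so large that $P-\frac\mu2|\cdot-x|^2<\theta+\sigma$ on $\overline B_1(x)$, and $\psi_i-\frac\mu2|\cdot-x|^2<0$ near $\partial B_1(x)$. Maximize
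\[
G_i(\xi,\xi')=u_i(\xi)-\tilde u_i(\xi')-\tfrac12\mu\ve_i|\xi-x|^2
\]
over $\xi\in\overline B_1(x)\cap\{|y|\le\rho\}$ and $|\xi-\xi'|\le K\mu\ve_i$. On this set $|\tilde u_i(\xi')-\tilde u_i(\xi)|\le C\rho K\mu\ve_i$. Fix $\rho$ so small that this is at most $\sigma\ve_i$, and that $r_i\le1$ there for large $i$. Then $G_i\le(\theta+2\sigma)\ve_i$ for $\xi$ in a fixed neighborhood of the boundary, while $\max G_i\ge(\theta+3\sigma)\ve_i$. Also $G_i\le0$ if $\xi\notin\cD_i$. This contradicts Lemma \ref{lem-compare}, and proves the claim.

In both cases $\sup_{B_1}|P|=1$. If $S_i>1$ along the subsequence, maximality would give $\sup_{B_{1/\Lambda}}|P|\le\Lambda^{-\gamma}$, contrary to the choice of $\Lambda$. So $S_i=1$ for large $i$.
\end{proof}

\section{Symmetry and uniqueness}\label{sec5}

\subsection{Rotational symmetry}

\begin{proposition}\label{prop-sym}
After a rigid motion, each $u\in\cA$ is $O(m+1)$-invariant and satisfies $u_R\to U$ as $R\to\infty$, for some $m$.
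\end{proposition}
\begin{proof}
By Lemma \ref{lem-cyl} we may assume $u_{R_i}\to U$ for some $R_i\to\infty$. Consider the rigid motions $g$ obtained by exponentiating translations in $y$ and rotations in the $(y_j,z_k)$-planes. The corresponding variations of $U$ are nonzero multiples of $y_j$ and $y_jz_k$. So the map sending $g$ to the integrals of $\chi\cdot(U\circ g)$ against these functions is a local diffeomorphism, and it vanishes at the identity. By Brouwer's theorem there are $g_i\to\mathrm{id}$ such that $u_i=u_{R_i}\circ g_i$ satisfies
\[
\int\chi u_iy_j=\int\chi u_iy_jz_k=0 .
\]
For $J\in\mathfrak{so}(m+1)$, the function $w_i=\langle Jy,D_yu_i\rangle$ solves $\cL w_i=0$ and has at most quadratic growth. Integration by parts gives $\int\chi w_iP=0$ for all $P\in\cP_2$. By Proposition \ref{prop-key}, $w_i\equiv0$ for large $i$. Letting $J$ run through a basis, we see that $u_i$ is $O(m+1)$-invariant for large $i$.

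Fix such an $i$. The limits of $(u_i)_R$ as $R\to\infty$ form a connected set of invariant cylinder functions, and one of them is close to $U$. Since $U$ is isolated among invariant cylinder functions, this set is $\{U\}$.
\end{proof}

\subsection{Uniqueness}
From now on $\cM_\delta$ denotes the set of all $O(m+1)$-invariant $u\in\cA$ with $|u-U|\le\delta(1+|x|^2)$. It is invariant under $u\mapsto u_R$ for $R\ge1$.

\begin{proof}[Proof of Theorem \ref{thm-class}(i)]
Suppose $u_i,\tilde u_i\in\cM_{\delta_i}$ are counterexamples with $\delta_i\to0$. Add a constant of size $O(\delta_i)$ to $\tilde u_i$ so that $\int\chi(u_i-\tilde u_i)=0$. Truncate both at the larger of their values of $a$. This does not affect them on the support of $\chi$. By case (N) of Proposition \ref{prop-key}, their normalized difference subconverges to a nonzero invariant element of $\cP_2$,
\[
P=c+\langle\beta,z\rangle+\tfrac12\langle Qz,z\rangle-b(\tr Q)U .
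\]
But $D_z^2P$, $D_zP$ and $P$ have zero integral against $\chi$. So $Q$, $\beta$ and $c$ vanish in turn, a contradiction.
\end{proof}

\subsection{Derivatives along the axis}
Let $V$ be the space of vectors $e$ for which $D_eu$ is constant on $\cD$. If $u_R\to U$, then $V\subset\R^\ell$.

\begin{lemma}\label{lem-grad}
There is $\eta(\delta)$, tending to zero with $\delta$, such that for $u\in\cM_\delta$ and $e\in\R^\ell$,
\begin{equation}\label{grad}
\big|D_eu-\langle\beta+Qz,e\rangle\big|\le\eta(\delta)\,|Qe|\,(1+|x|)^2\quad\text{on }\cD .
\end{equation}
In particular $\ker Q=V$.
\end{lemma}
\begin{proof}
Both sides vanish if $e\in V$. Take $u_i\in\cM_{\delta_i}$ with $\delta_i\to0$, and $e_i\notin V(u_i)$. Apply Proposition \ref{prop-key} with $d=1$ to $w_i=D_{e_i}u_i-\langle\beta_i,e_i\rangle$. The limit is affine, invariant and has zero integral against $\chi$. So it equals $\langle\zeta,z\rangle$, where $\zeta=\lim Q_ie_i/\omega_i\ne0$. Since $\gamma<2$, the growth bound turns locally uniform convergence into \eqref{grad}.
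\end{proof}

\section{Proof of Theorems \ref{thm-structure} and \ref{thm-blowup}}\label{sec6}

Fix $u\in\cA$, placed as in Proposition \ref{prop-sym}. Let $Z=V^\perp\cap\R^\ell$ and $Q_R=Q(u_R)$. Then $Q_R\to0$, and $Q_R$ is invertible on $Z$ for large $R$. By \eqref{grad}, $|Q_{R'}e-Q_Re|=o(|Q_Re|)$ for $R\le R'\le2R$. Hence $|Q_Re|\ge R^{-o(1)}|e|$ for $e\in Z$. Now evaluate \eqref{grad} for $u_R$ at $p/R$, with $p\in\cD$ fixed. There $Du_R=O(1/R)$, so $\langle\beta(u_R),e\rangle=o(|Q_Re|)$ for $e\in Z$. If $Z\ne0$, we conclude that
\begin{equation}\label{linear}
\begin{aligned}
D_eu_R&=\langle Q_Re,z\rangle+o(|Q_Re|)(1+|x|)^2\qquad\text{uniformly in }e\in Z,\\
D_zu_R&=Q_Rz+o(|Q_R|)(1+|x|)^2 .
\end{aligned}
\end{equation}

\subsection{The sign of $Q$}

\begin{lemma}\label{lem-sign}
For large $R$, $Q_R$ is positive definite on $Z$.
\end{lemma}
\begin{proof}
Assume $Z\ne0$, write $Q=Q_R$, and let $e\in Z$. For $t\in[-4,-1]$ put $\rho(z,t)=\sup\{|y|:u_R(y,z)\le-t\}$. Let $\psi(z,t)$ be the value of $D_eu_R$ where $|y|=\rho$, and set $\psi=0$ if there is no such $y$. Then $|\psi|\le C|Qe|(1+|z|)^2$. Define
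\[
G=(4\pi b|t|)^{-\ell/2}e^{-|z|^2/(4b|t|)},\qquad p(t)=-\int\psi\,D_zG\,dz .
\]
Let $P_Re$ be the projection of $p(-1)$ to $Z$. By scaling, the projection of $p(-4)$ is $P_{2R}e$. By \eqref{linear}, $P_R=(I+o(1))Q_R$ on $Z$.

Let $\Lambda=|Q|^{-1/10}$. For $|z|\le2\Lambda$, \eqref{linear} gives $u_R(y,z)=u_R(y,0)+o(1)(1+|y|^2)$. So over $|z|\le\Lambda$ the flow is uniformly and smoothly close to the cylinder. Its radius satisfies
\[
\rho_t=-\rho^{-1}F(1,\dots,1,k_1,\dots,k_\ell),
\]
where the $k_i$ are the eigenvalues of $-\rho(I+D\rho\otimes D\rho)^{-1}D^2\rho$. Differentiating $u_R=-t$ gives $D\rho=\rho_tD_zu_R$. Thus $\psi=D_e\rho/\rho_t$ is a quotient of two solutions of the linearized equation, and
\[
\psi_t=a^{ij}\psi_{ij}+\Big(c^j+2a^{ij}\frac{\rho_{it}}{\rho_t}\Big)\psi_j,
\]
with $a^{ij}=b\delta^{ij}+O(|D^2\rho|+|D\rho|^2)$ and $c^j=O(|D\rho||D^2\rho|)$.

By the Schauder estimates, the derivatives of $\psi$ and of $D\rho$ are bounded by $C|Qe|(1+|z|)^2$ and $C|Q|(1+|z|)^2$ respectively. In particular \eqref{linear} may be differentiated on compact sets. There $\psi_{ij}=o(|Qe|)$, and
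\[
\frac{\rho_{it}}{\rho_t}=\partial_t(D_{z_i}u_R)+\frac{\rho_{tt}}{\rho_t}D_{z_i}u_R=\frac{(Qz)_i}{2|t|}+o(|Q|).
\]
Consequently
\[
\psi_t-b\Delta\psi=\frac b{|t|}\langle Qz,Qe\rangle+|Q||Qe|\,\sigma_R,
\]
where $\sigma_R\to0$ on compact sets, and $\sigma_R$ has a uniform polynomial bound on $|z|\le\Lambda$. Multiply by $-D_zG$ and a cutoff at radius $\Lambda$, and integrate. The cutoff errors are $O(e^{-c\Lambda^2})|Qe|$. With $\lambda=b\log4$ we obtain
\begin{equation}\label{riccati}
P_{2R}=\big(I-\lambda Q_R+o(|Q_R|)\big)P_R .
\end{equation}

Write $P_j,Q_j$ for the values at $R=2^j$, and $\tau_j=\tr P_j$. By \eqref{riccati}, $\tau_j-\tau_{j+1}=(\lambda+o(1))\tr Q_j^2$. Since $P_j\to0$, it follows that $\tau_j>0$ and
\begin{equation}\label{trace}
|P_j|\le\sum_{i\ge j}|P_{i+1}-P_i|\le C\sum_{i\ge j}\tr Q_i^2\le C\tau_j .
\end{equation}
Let $k=\dim Z$. The signature of $Q_R$ is eventually constant. If $Q_R$ is not positive definite on $Z$, then $(\tr Q_j)^2\le(k-1)\tr Q_j^2$, and \eqref{riccati} gives
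\[
\log\frac{|\det P_j|}{|\det P_{j+1}|}=(\lambda+o(1))\tau_j\le(k-1+o(1))\log\frac{\tau_j}{\tau_{j+1}} .
\]
Hence $|\det P_j|\ge c\,\tau_j^{k-1/2}$. This contradicts \eqref{trace}, since $\tau_j\to0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-class}(ii)]
For $u\in\cM_\delta$ with $\delta$ small, $u_R\to U$, since $U$ is isolated among invariant cylinder functions. By Lemma \ref{lem-grad}, $\ker Q_R=V$ for all $R\ge1$. So the signature of $Q_R$ does not depend on $R$, and Lemma \ref{lem-sign} applies. For $e\in V$ we have $D_eu=\langle\beta,e\rangle$.
\end{proof}

\subsection{Compact solutions and translators}
Let $\cS$ be the set of limits of sequences $x_i\in\cR$ with $r(x_i)\to0$. Together with Proposition \ref{prop-sym}, the next result proves Theorem \ref{thm-structure}.

\begin{proposition}\label{prop-structure}
After a translation in $Z$, there are orthonormal coordinates $x_j$ on $V^\perp$ such that $u$ is even in each $x_j$, nondecreasing in $|x_j|$, and tends to $+\infty$ on $V^\perp$. Moreover, one of the following holds.
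\begin{enumerate}
\item[(i)] $u$ is invariant under $V$, $\cS\subset V$, and $x_jD_ju>0$ wherever $x_j\ne0$ and $u>\min u$.
\item[(ii)] $\cS=\emptyset$, and on $\cD$ the function $u$ is the sum of a smooth function on $V^\perp$ and a nonzero linear function on $V$.
\end{enumerate}
\end{proposition}
\begin{proof}
Suppose first that $D_eu$ is a positive constant for some $e\in V$. Then $\cS=\emptyset$. For $p\in\cD$, the ray $p+se$, $s\ge0$, stays in $\cD$, and $r$ is constant along it. By \eqref{lip}, $u\to\infty$ along every parallel ray. So $u$ is a truncation of a function in $\cA$ with $a=-\infty$ and of the form (ii), and we replace $u$ by that function. If there is no such $e$, then $u$ is invariant under $V$.

\emph{Reflections.} By \eqref{linear}, the map
\[
z_0\longmapsto Q_R^{-1}\,\mathrm{pr}_Z\,\beta\big(u_R(\cdot+z_0)\big)
\]
is uniformly close to the identity on the unit ball of $Z$. So it vanishes at some $z_0=o(1)$. For large $R$, the function $u_R(\cdot+z_0)$ lies in $\cM_\delta$ and has $\beta\in V$. Reflection along an eigenvector in $Z$ of its matrix $Q$ preserves $\beta$, $Q$ and the integral against $\chi$. By the uniqueness proved in Section \ref{sec5}, it preserves the function. We move the origin to $Rz_0$. As coordinates $x_j$ we take the $y_j$ and those given by these eigenvectors.

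\emph{Monotonicity.} The function $\psi=D_ju$ is odd in $x_j$. By Proposition \ref{prop-key},
\begin{equation}\label{coord}
\frac{\psi(Rx)}{\sup_{B_R}|\psi|}\longrightarrow x_j\qquad(R\to\infty),
\end{equation}
locally uniformly and smoothly off the axis. The sign comes from Lemma \ref{lem-sign} for the coordinates on $Z$, and from $u_R\to U$ for the others. Let $\psi^-=\max(-\psi,0)$ on $\{x_j>0\}$, and $\psi^-=0$ elsewhere. For large $R$, oddness and \eqref{coord} show that $\psi^-=0$ on $\overline B_{2R}\cap\{r\ge R/(4K_1)\}$. Lemma \ref{lem-max}(a) then gives $\sup_{B_R}\psi^-\le\frac14\sup_{B_{2R}}\psi^-$. Since $\psi$ grows at most linearly, $\psi^-\equiv0$.

\emph{Properness.} By \eqref{coord}, $|D_ju|\ge c$ at points of $\cD\cap V^\perp$ with $|x|$ large and $|x_j|\ge|x|/(n+1)$. In particular $\cS\cap V^\perp$ is compact. Suppose a sublevel set of $u$ in $V^\perp$ is unbounded. By monotonicity it contains a coordinate axis $\R e$, and necessarily $e\in Z$. Take $p\in\cD\cap V^\perp$ with $\langle p,e\rangle\ge0$. Then $u(p+se)\ge cs$ for large $s$. On the other hand $r(p+se)=o(s)$, so \eqref{lip} gives $u(p+se)\le u(se)+o(s)$. This is a contradiction.

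\emph{Regularity.} It remains to prove (i) when $u$ is invariant under $V$. We work in $V^\perp$. Let $c_*=\max_{\cS}u$, or $c_*=a$ if $\cS$ is empty. The level sets above $c_*$ are smooth and closed. They are connected, because by monotonicity their two sides are. They meet $\{x_j=0\}$ orthogonally, so their halves $\{x_j>0\}$ are connected too. By the strong maximum principle and \eqref{coord}, $D_ju>0$ on these halves.

Suppose $x\in\cS$, $u(x)=c_*$ and $x_j>0$. Apply Lemma \ref{lem-max}(b) to $D_ju$, with a small fixed $\rho$, at points $q_i\to x$ with $r(q_i)\to0$. We obtain a sheet at a point of $\{x_j>0,\ u\ge c_*\}$ at which $D_ju=0$. By the strong maximum principle $D_ju$ vanishes on the earlier part of this sheet, a contradiction. So $\cS$ is empty, or else $c_*=u(0)=\min u$ and $\cS=\{0\}$.
\end{proof}

\subsection{Blow-up limits}

\begin{proof}[Proof of Theorem \ref{thm-blowup}]
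Let $u_i$ be the rescaled arrival functions in normal coordinates at $p_i$, truncated at time $t_i$. By Section \ref{sec-class} they subconverge to some $u\in\cA$ with $a=0$. The inscribed balls of Lemma \ref{lem-nc} pass to the limit. In particular $\{u=0\}$ has interior points. In case (i) of Proposition \ref{prop-structure}, monotonicity shows that $\{u=0\}$ contains a neighborhood of $V$. So $\cS=\emptyset$ in both cases.

Suppose $x_i\in\cD_i$, $x_i\to x$ and $r_i(x_i)\to0$. Then $x\in\overline\cR$ by (A2), and $r\le C|\cdot-x|$ by (A1). So $x\in\cS$, which is impossible. Thus $r_i$ is bounded above and away from zero on bounded sets. Now \eqref{deriv} gives smooth convergence up to $t=0$, and the limit is a model.
\end{proof}

\section{Existence of the models}\label{sec7}

We now prove Theorem \ref{thm-class}(iii), so $F$ is inverse concave. Put $v_m=m/F_m$. Let $\cC$ be the set of $O(m+1)$-invariant $u\in\cA$ with $a=-\infty$, $v\le v_m$, convex sublevel sets, and inscribed radius at least $F_mr$. We take the constants defining $\cA$ large enough to include the limits constructed below. The set $\cC$ is closed, and by Proposition \ref{prop-structure} its members are arrival functions of convex models.

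\begin{lemma}\label{lem-nbhd}
Every $\cM_\delta$ contains a neighborhood of $U$ in $\cC$.
\end{lemma}
\begin{proof}
Let $u_i\to U$ in $\cC$ and $S_i\ge1$. Lemma \ref{lem-cyl}, with $\Theta=v_m$, shows that every limit of $(u_i)_{S_i}$ is an invariant cylinder function. Since $U$ is isolated among these and $(u_i)_S$ is continuous in $S$, we get $\sup_{S\ge1}\sup_{B_1}|(u_i)_S-U|\to0$.
\end{proof}

\subsection{Centered solutions}

\begin{lemma}\label{lem-oval}
For each small $Q\ge0$ there is a unique $u^Q\in\cC\cap\cM_\delta$ with $u^Q(0)=0$ and data $(0,Q)$. It is even, and it depends continuously on $Q$.
\end{lemma}
\begin{proof}
For $\ve\in(0,1]^\ell$ consider the ellipsoid $\{|y|^2+\sum\ve_jz_j^2\le1\}$. At a boundary point put $s=|(y,\ve_1z_1,\dots,\ve_\ell z_\ell)|\le1$. There is an inscribed ball of radius $s$ there. The principal curvatures lie in $(0,1/s]$, and $m$ of them equal $1/s$. So $\kappa/H$ is a convex combination of permutations of $\frac1m(1,\dots,1,0,\dots,0)$. It follows that
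\[
v\le v_m,\qquad r\le s/F_m\le 1/F_m,\qquad|\langle Y,\partial_{z_j}\rangle|\le\sqrt{\ve_j}/F_m .
\]
By \cite{And07}, the flow from this ellipsoid stays smooth and convex until it shrinks to the origin. The bounds for $v$, $r$ and $\langle Y,\partial_{z_j}\rangle$ by constants persist, by \eqref{ev1} and \eqref{ev2}. The inscribed radius stays at least $F_mr$, by \cite{ALM}. The extinction time is at least that of the unit ball, so Proposition \ref{prop-curv} applies uniformly in $\ve$.

Let $u^\ve$ be the arrival function with $u^\ve(0)=0$. Comparison with dilated ellipsoids shows that it is continuous in $\ve$. The limits of $u^\ve_R$ as $R\to0$, with $\ve$ varying arbitrarily, form a compact set $\cC_0\subset\cC$. For all these functions, symmetry and convexity give $z_jD_{z_j}u\ge0$. So $\beta=0$, and $Q$ is diagonal with entries
\[
Q_j=-\int D_{z_j}\chi\,D_{z_j}u\ge0 .
\]

We claim that $U$ is the only member of $\cC_0$ with $Q=0$. If $Q_j=0$, then $D_{z_j}u$ vanishes at a regular point with $z_j>0$. By the strong maximum principle it vanishes on all earlier slices. Then it vanishes identically, since otherwise Proposition \ref{prop-key} would give it a nonzero affine limit at large scales. So $u$ depends only on $|y|$, and $u=U$.

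If $\ve_j=1$ for some $j$, then $u^\ve$ is invariant under rotations in $(y,z_j)$, whereas $U$ is not. So there is $c_0>0$ such that $|Q(u^\ve_R)|\ge2c_0$ for all such $\ve$ and all small $R$. On the other hand $Q_j(u^\ve_R)\le C\sqrt{\ve_j}/R$. Consider the map
\[
[R^4,1]^\ell\to[0,\infty)^\ell,\qquad\ve\mapsto\big(\max\{Q_j(u^\ve_R)-CR,0\}\big)_j .
\]
Its $j$th component vanishes on the face $\ve_j=R^4$. Extend it to a larger cube by odd reflection in these faces. On the boundary of that cube it has norm at least $c_0$ and preserves the closed orthants, so it has degree one. Hence the original map takes every value in $[0,\infty)^\ell$ of norm less than $c_0$.

Letting $R\to0$ and rotating in $z$, we realize every small $Q\ge0$. By the claim, these solutions tend to $U$ as $Q\to0$. So they lie in $\cM_\delta$ by Lemma \ref{lem-nbhd}. Uniqueness is Theorem \ref{thm-class}(i), and continuity follows from uniqueness and compactness.
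\end{proof}

\subsection{The general case}

\begin{proof}[Proof of Theorem \ref{thm-class}(iii)]
The set $\mathcal N=\{u\in\cC\cap\cM_\delta:u(0)=0\}$ is compact. The map $\mathcal J=(\beta,Q)$ is continuous and injective on it. Let $\mathcal O\subset\cM_\delta$ be an open neighborhood of $U$ in $\cC$. Choose $\eta>0$ such that $u\in\mathcal N$ and $|\mathcal J(u)|<\eta$ imply $u\in\mathcal O$. Put
\[
\mathcal W=\{(\beta,Q):|(\beta,Q)|<\eta,\ Q>0\}.
\]
The set $\mathcal J(\mathcal N)\cap\mathcal W$ is closed in $\mathcal W$, and it is nonempty by Lemma \ref{lem-oval}. We show that it is open.

Let $u\in\mathcal N$ with $\mathcal J(u)\in\mathcal W$. Then $V=0$. By Proposition \ref{prop-structure}, $u$ is proper and is even about a point $z_*$ of the axis. For a large fixed $R$, the function $R^{-2}(u(z_*+R\,\cdot)-u(z_*))$ lies in $\mathcal N$ and has small data $(0,Q_*)$ with $Q_*>0$. So it equals $u^{Q_*}$. For $(z_0,Q)$ near $(z_*,Q_*)$ define
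\[
u_{z_0,Q}(x)=R^2u^Q\Big(\frac{x-z_0}R\Big)-R^2u^Q\Big(\frac{-z_0}R\Big).
\]
These functions lie in $\mathcal O$, and hence in $\mathcal N$. They are pairwise distinct, because $z_0$ is the only center of symmetry of $u_{z_0,Q}$. Thus $(z_0,Q)\mapsto\mathcal J(u_{z_0,Q})$ is a continuous injection from an open subset of $\R^\ell\times\mathrm{Sym}(\ell)$ into the same space. By invariance of domain, its image is a neighborhood of $\mathcal J(u)$.

Since $\mathcal W$ is connected, $\mathcal J(\mathcal N)\supset\mathcal W$. By compactness, $\mathcal J(\mathcal N)\supset\overline{\mathcal W}$. The translators arise in this last step.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
Comparison with geodesic spheres gives $T<\infty$. The speed $E_k/E_{k-1}$ has bounded gradient on $\Gamma_k$, so Proposition \ref{prop-pinch} gives \eqref{pinch} in both cases. If the curvature stayed bounded, \eqref{deriv} would allow the flow to be continued. Now apply Theorems \ref{thm-blowup}, \ref{thm-structure} and \ref{thm-class}, after increasing $C_0$ and decreasing $\alpha$ if necessary.
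\end{proof}

\end{document}
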